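# Global exact controllability, in any time, of a 1D Bose–Einstein condensate in a time-varying box

Claude

*Autonomous unpublished manuscript*

**Abstract.** A one-dimensional condensate is confined between a fixed wall and a movable wall, whose position is the only control. We prove that any state in $H^3_{(0)}$ can be steered exactly to any other state of the same mass, in any prescribed time. This holds for every smooth gauge-invariant nonlinearity, in particular for the focusing and defocusing cubic ones of any strength. We also show that the local theorem of Beauchard, Lange and Teismann has no exceptional chemical potential. The proof combines a Fredholm property of the linearized system with geometric optics, the wall being used as a mirror.

**Key words:** quantum systems, controllability of PDEs, moving boundary.

## 1 Introduction

### 1.1 Background and original problem

In units where $\hbar=2m=1$, a condensate in a box of variable length $L(\tau)$ obeys

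$$i\partial_\tau\Phi=-\partial_z^2\Phi+F(|\Phi|^2)\Phi,\quad z\in(0,L(\tau)),\qquad \Phi(\tau,0)=\Phi(\tau,L(\tau))=0. \tag{1}$$

The state is $\Phi$, whose $L^2$-norm is conserved, and the control is $L$. Throughout, $F\in C^\infty(\mathbb R,\mathbb R)$ is arbitrary. The model of Band, Malomed and Trippenbach [3] corresponds to $F(r)=\mp r$, the upper sign being the focusing case.

For that model, Beauchard, Lange and Teismann [6] proved local exact controllability around the ground state, for chemical potentials outside a countable set. They asked about other nonlinearities, excited states and global exact controllability. We prove global exact controllability for every $F$, with no condition on the time.

### 1.2 Change of variables

As in [3, 6], set $t=\int_0^\tau L^{-2}$, $x=z/L$, $\psi=L\Phi$ and $u=\dot L/L$, where the dot is $d/dt$. Then (1) becomes

$$i\partial_t\psi=-\partial_x^2\psi+L^2F(|\psi|^2/L^2)\psi+iu\,\partial_x(x\psi),\qquad \psi(t,0)=\psi(t,1)=0. \tag{2}$$

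For $F(r)=\mp r$, this is the system of [6]. Writing $\psi=L^{1/2}e^{iux^2/4}\xi$ gives

$$i\partial_t\xi=A\xi+v(t)x^2\xi+N(L,\xi),\qquad v=\tfrac14(\dot u-u^2),\quad N(L,\xi)=L^2F(|\xi|^2/L)\xi, \tag{3}$$

where $A=-\partial_x^2$ with Dirichlet conditions on $(0,1)$.

A *control* on $[0,T]$ is a positive function $L\in H^2(0,T)$ with $\dot L(0)=\dot L(T)=0$. Its physical duration is $\tau^*=\int_0^TL^2dt$. Controls with $L(0)=L(T)=1$ correspond exactly to

$$u\in\dot H^1_0(0,T):=\Big\{u\in H^1_0((0,T),\mathbb R):\ \int_0^Tu=0\Big\}.$$

Solutions of (1) and (2) are those obtained from mild solutions $\xi\in C^0([0,T],H^3_{(0)})$ of (3), where

$$H^3_{(0)}=\{f\in H^3(0,1):\ f=f''=0\text{ at }0\text{ and }1\}.$$

### 1.3 Main results

Let $\mathcal S$ be the set of functions in $H^3_{(0)}$ with a given, arbitrary, nonzero $L^2$-norm.

**Theorem 1.** *Let $F\in C^\infty(\mathbb R,\mathbb R)$, $T>0$, $\tau^*>0$ and $\psi_0,\psi_f\in\mathcal S$. There exists $u\in\dot H^1_0(0,T)$ such that $L(t)=\exp\int_0^tu$ has physical duration $\tau^*$, and the solution of (2) with $\psi(0)=\psi_0$ exists on $[0,T]$ and satisfies $\psi(T)=\psi_f$. Near any given pair, $u$ can be chosen as a $C^1$ function of $(\psi_0,\psi_f)$.*

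The rescaled and physical times are thus both arbitrary, independently of each other. The proof also allows arbitrary initial and final lengths.

The controls of Theorem 1 are large. The second result concerns small controls. For $\mu>\mp\pi^2$, let $\phi_\mu$ be the positive solution of $\phi''\pm\phi^3=\pm\mu\phi$ with $\phi(0)=\phi(1)=0$.

**Theorem 2.** *Let $F(r)=\mp r$ and $T>0$. For every $\mu>\mp\pi^2$ there are a neighborhood $\mathcal U$ of $\phi_\mu e^{\pm i\mu T}$ in the sphere $\mathcal S$ containing $\phi_\mu$, and a $C^1$ map $\Upsilon:\mathcal U\to\dot H^1_0(0,T)$, such that $\Upsilon(\phi_\mu e^{\pm i\mu T})=0$ and $u=\Upsilon(\psi_f)$ steers (2) from $\phi_\mu$ to $\psi_f$.*

This is the main theorem of [6] with an empty exceptional set.

### 1.4 Structure of this article

Section 2 treats the Cauchy problem, and Section 3 describes a fast compression of the box. Section 4 shows that an open set of states can be reached quickly from any state. Section 5 shows that this set can be made to contain a compactly supported state of a special form. Section 6 connects any two such states approximately. Theorem 1 is proved in Section 7 and Theorem 2 in Section 8. Section 9 contains final remarks. Two asymptotic lemmas are proved in the appendices.

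### 1.5 A brief review of earlier work

For the linear equation in a variable box, Beauchard [5] proved exact controllability between neighborhoods of eigenstates. Global approximate controllability in $L^2$, without a prescribed time, is due to Balmaseda, Lonigro and Pérez-Pardo [2]; see also Duca, Joly and Turaev [13]. For the cubic equation, Castelli and Teismann [11] verified the spectral hypotheses of [6] at particular values of $\mu$ by rigorous numerics.

On a fixed domain with bilinear controls, Nersesyan [17] obtained global exact controllability of linear equations in large time. Duca and Nersesyan [14] proved a local result for the cubic Dirichlet problem with four controls. The closest global result is that of Nersesyan [19]: exact controllability in any time on the circle, with five control potentials, for defocusing or weakly focusing power nonlinearities. See also [9] for singular bilinear controls. Theorem 1 uses one scalar control and puts no condition on the sign, size or form of $F$.

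Several ideas below come from elsewhere.

- The functional setting is that of Beauchard and Laurent [7].
- Closedness of the linearized reachable set is obtained by compactness, as in [14]. The regularity of its annihilator is proved in the manner of Bardos, Lebeau and Rauch [4].
- Choosing a control of maximal rank is classical in geometric control [16].
- Steering a state by a phase and a mass-preserving diffeomorphism is the strategy of Beauchard and Pozzoli [8], developed in Sobolev norms in [18]. Superposed copies of a state are used in [19] to remove zeros; here they create zeros.
- Section 3 rests on the explicit solutions for a wall of constant speed [12]. Section 6 is a space-time analogue of two-surface beam shaping in optics [15], justified by weakly nonlinear geometric optics [10].
- The symmetry used in Section 8 is the recursion operator of the cubic equation [1].

### 1.6 Notation

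Function spaces are regarded as real, with pairing $(f,g)=\mathrm{Re}\int_0^1f\bar g$. We write $\lambda_k=k^2\pi^2$, and $f_k$ for the coefficients of $f$ in the basis $\sqrt2\sin(k\pi x)$. For $s\in\mathbb R$, the space $H^s_{(0)}$ has the norm $\|f\|_s^2=\sum\lambda_k^s|f_k|^2$. It consists of the odd 2-periodic distributions of class $H^s$. Finally, $\tilde f$ denotes the odd extension of $f$ to $[-1,1]$, extended by zero to $\mathbb R$.

## 2 Well-posedness and the end-point map

Along a solution of (3), put $\mathcal V(t)=\partial_\xi N(L(t),\xi(t))$. This operator is symmetric for $(\cdot,\cdot)$. The homogeneous linearized equation is

$$i\partial_t\zeta=(A+vx^2+\mathcal V)\zeta. \tag{4}$$

**Proposition 3.** *For every control $L$ and every $\xi_0\in H^3_{(0)}$, equation (3) has a unique maximal solution. It conserves the $L^2$-norm and continues as long as it is bounded in $L^\infty$.*

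*Suppose it exists on $[0,T]$. Then so do the solutions with nearby data and controls $Le^\ell$, for $\ell\in H^2_0((0,T),\mathbb R)$ small, and $\xi(T)$ is a $C^1$ function of $(\xi_0,\ell)$. Its derivative in $\xi_0$ is the flow of (4), an automorphism of $H^3_{(0)}$. Its derivative in the direction $\ell$ is $\eta(T)$, where $\eta(0)=0$ and $\eta$ solves (4) with the source*

$$\tfrac14(\ddot\ell-2u\dot\ell)\,x^2\xi+\ell\,L\partial_LN(L,\xi).$$

**Proof of Proposition 3:** The cubic case is in [6, Sections 3 and 4], and the argument is the same in general. By [7, Lemma 1], the map $f\mapsto\int_0^te^{-i(t-s)A}f(s)ds$ is bounded from $L^2((0,T),H^3\cap H^1_0)$ to $C^0([0,T],H^3_{(0)})$, uniformly for bounded $T$. The map $N$ is smooth on $(0,\infty)\times H^3_{(0)}$ and satisfies Moser's estimate $\|N(L,\xi)\|_3\le C(\|\xi\|_{L^\infty})\|\xi\|_3$, locally uniformly in $L$.

A contraction argument gives local solutions. While $\xi$ is bounded in $L^\infty$,

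$$\|\xi(t)\|_3^2\le C\|\xi_0\|_3^2+C\int_0^t(1+v^2)\|\xi\|_3^2,$$

so Gronwall's lemma gives the continuation criterion. The linearized equation is solved in the same way. The implicit function theorem, applied to Duhamel's formula, gives the remaining assertions. $\square$

A *configuration* is a pair $(L,\xi)\in(0,\infty)\times\mathcal S$. Its physical wave function is $L^{-1/2}\xi(z/L)$. A *move* is a control together with a solution on $[0,T]$, and its *size* is $T+\tau^*$.

Moves can be concatenated. They can also be reversed, by $(L,\xi)(t)\mapsto(L,\bar\xi)(T-t)$. For a fixed control, $\xi_0\mapsto\xi(T)$ is therefore a homeomorphism between open subsets of $\mathcal S$.

A move is *regular* if the end-point map

$$\Theta:\ \ell\mapsto(\xi(T),\tau^*)\in\mathcal S\times\mathbb R$$

is a submersion at $\ell=0$. This is an open condition, and a concatenation containing a regular move is regular.

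To describe the range of $d\Theta(0)$, let $\zeta$ solve (4), let $c\in\mathbb R$, and put

$$\sigma=(x^2\xi,\zeta),\qquad\rho=(L\partial_LN(L,\xi),\zeta).$$

The flow of (4) preserves the form $(i\,\cdot,\cdot)$. Hence, if $d\Theta(0)\ell=(\eta(T),\delta\tau)$,

$$(i\eta(T),\zeta(T))+c\,\delta\tau=\int_0^T\Big[\tfrac14(\ddot\ell-2u\dot\ell)\sigma+\ell(\rho+2cL^2)\Big]dt. \tag{5}$$

Thus $(\zeta,c)$ annihilates the range if and only if

$$\frac{d}{dt}(\dot\sigma+2u\sigma)=-4\rho-8cL^2\quad\text{on }(0,T). \tag{6}$$

The pair $(i\xi,0)$ always does so. It expresses conservation of mass.

## 3 Fast compression

When the wall moves inwards at a high constant speed, the state becomes a sum of reflected copies of itself.

**Lemma 4.** *Let $L_0>0$, $\Lambda>1$, and let $K\subset H^3_{(0)}$ be compact. For every large $\omega$ there is a monotone control from $L_0$ to $L_0/\Lambda$, with $T=O(1/\omega)$, having the following properties. For $\xi_0\in K$ the solution exists on $[0,T]$ and is bounded in $L^\infty$ independently of $\omega$. With $y_j=(x+2j)/\Lambda$,*

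$$\xi(T,x)=\Lambda^{-1/2}\sum_{j\in\mathbb Z}e^{i\omega j(x+j)}\,\tilde\xi_0(y_j)+o(1), \tag{7}$$

$$\omega^{-1}\partial_x\xi(T,x)=i\Lambda^{-1/2}\sum_{j\in\mathbb Z}j\,e^{i\omega j(x+j)}\,\tilde\xi_0(y_j)+o(1) \tag{8}$$

*as $\omega\to\infty$, uniformly in $x\in[0,1]$ and $\xi_0\in K$. The same statements hold for solutions of (4) with $\zeta(0)\in K$.*

The proof is in Appendix A.

## 4 Controllability of the linearized system

The goal of this section is the following result.

**Proposition 5.** *From every configuration there are regular moves of arbitrarily small size.*

### 4.1 A wall at rest

In this subsection $L$ is constant on $I=[0,T]$, and $\xi$ is a solution on $I$. By transposition $\mathcal V$ is bounded on $H^{-3}_{(0)}$, so (4) is well posed in that space. Let $\mathcal Y$ be the space of $\zeta\in C^0(I,H^{-3}_{(0)})$ such that $(i\partial_t-A)\zeta\in L^2(I,H^{-3}_{(0)})$.

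**Lemma 6.**

*(i) The pairing $(x^2f,\zeta)$ extends to a bounded bilinear map $C^0(I,H^3_{(0)})\times\mathcal Y\to L^2(I)$.*

*(ii) Assume $\partial_x\xi(\cdot,1)\not\equiv0$. Let $\zeta^n\in\mathcal Y$ satisfy $\|\zeta^n(0)\|_{-3}\to1$, $\zeta^n(0)\rightharpoonup0$, and $(i\partial_t-A-\mathcal V)\zeta^n\to0$ in $L^2(I,H^{-3}_{(0)})$. Then $\sigma^n=(x^2\xi,\zeta^n)$ tends to zero weakly in $L^2(I)$, and $\liminf\|\sigma^n\|_{L^2}>0$.*

**Proof of Lemma 6:** Put $q=\frac23(x^3-x)$ and $\nu(t)=\partial_xf(t,1)$. Then $r=x^2f-\nu q$ belongs to $C^0(I,H^3_{(0)})$, and $q_k=4\sqrt2(-1)^k(k\pi)^{-3}$. Therefore

$$(x^2f,\zeta)=\mathrm{Re}(\bar\nu G)+(r,\zeta),\qquad G=\sum_kd_k(t)e^{-i\lambda_kt},\quad d_k=q_ke^{i\lambda_kt}\zeta_k.$$

Here $\|d\|_{H^1(I,\ell^2)}\le C\|\zeta\|_{\mathcal Y}$ and $\|d(t)\|_{\ell^2}^2=32\|\zeta(t)\|_{-3}^2$.

Let $\beta\in C^1(I)$. After one integration by parts, the off-diagonal terms of $\int\beta|G|^2$ and the terms of $\int\beta G^2$ are bounded respectively by

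$$C\frac{\|d_j\|_{H^1}\|d_k\|_{H^1}}{|\lambda_j-\lambda_k|}\quad(j\ne k),\qquad C\frac{\|d_j\|_{H^1}\|d_k\|_{H^1}}{\lambda_j+\lambda_k}.$$

The families $(\lambda_j-\lambda_k)^{-1}$, $j\neq k$, and $(\lambda_j+\lambda_k)^{-1}$ are square summable. By Cauchy–Schwarz, both double series converge, with tails that are uniformly small on bounded subsets of $\mathcal Y$. Taking $\beta=1$ proves (i).

In (ii), well-posedness in both time directions shows that $\zeta^n$ is bounded in $\mathcal Y$, that $\zeta^n(t)\rightharpoonup0$ for each $t$, and that $\|\zeta^n(t)\|_{-3}$ is bounded below for large $n$. Every term of the two double series tends to zero, so

$$\int\beta|G^n|^2=32\int\beta\|\zeta^n\|_{-3}^2+o(1),\qquad\int\beta(G^n)^2=o(1).$$

By uniform approximation this holds for continuous $\beta$. Also $(r,\zeta^n)\to0$ in $L^2(I)$. Taking $f=\xi$, we obtain

$$\|\sigma^n\|_{L^2}^2=16\int_I|\partial_x\xi(t,1)|^2\,\|\zeta^n(t)\|_{-3}^2\,dt+o(1),$$

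which is bounded below. Weak convergence follows from (i). $\square$

By (i) and density, (5) remains valid on $I$ for $\zeta(0)\in H^{-3}_{(0)}$.

**Proposition 7.** *Assume $\partial_x\xi(0,1)\ne0$. The range of $d\Theta(0)$ is closed and has finite codimension in $H^3_{(0)}\times\mathbb R$. If moreover $\xi(0)$ is a finite sine sum, then every pair $(\zeta,c)$ annihilating this range has $\zeta(0)\in H^3_{(0)}$.*

**Proof of Proposition 7:**

*First step: Closed range.* By (5), the adjoint of $d\Theta(0)$ identifies with

$$(\zeta(0),c)\mapsto\tfrac14\ddot\sigma+\rho+2cL^2\in H^{-2}(I).$$

Suppose it does not have both closed range and finite-dimensional kernel. Then it sends some normalized weakly null sequence $(\zeta^n(0),c_n)$ to a sequence tending to zero. We have $c_n\to0$ and $\rho^n\to0$ in $L^2$, so $\ddot\sigma^n\to0$ in $H^{-2}$. Thus $\sigma^n$ is an affine function plus $o(1)$ in $L^2$. Being weakly null, it tends to zero strongly. This contradicts Lemma 6(ii).

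*Second step: Regularity.* If $\xi(0)$ is a finite sine sum, then $\xi$ is a smooth odd periodic solution. So (4) is well posed in every $H^s_{(0)}$, and $\rho$ is smooth in $t$. By (6), $\sigma$ is smooth too.

Assume $\zeta\in C^0(I,H^{2m-3}_{(0)})$ for some $m\ge0$. Then $\partial_t^j\zeta\in\mathcal Y$ for $j\le m$. On $[0,T/2]$, put

$$w_\varepsilon=\varepsilon^{-1}\big(\partial_t^m\zeta(\cdot+\varepsilon)-\partial_t^m\zeta\big).$$

Apply the same operations to (4) and to the identity $(x^2\xi,\zeta)=\sigma$. By Leibniz's rule and Lemma 6(i), $(i\partial_t-A-\mathcal V)w_\varepsilon$ is bounded in $L^2H^{-3}_{(0)}$, and $(x^2\xi,w_\varepsilon)$ is bounded in $L^2$. Moreover $w_\varepsilon(0)\to\partial_t^{m+1}\zeta(0)$ in $H^{-5}_{(0)}$.

If $\|w_\varepsilon(0)\|_{-3}$ were unbounded, normalizing would contradict Lemma 6(ii). So $\partial_t^{m+1}\zeta(0)\in H^{-3}_{(0)}$. By (4), $A^{m+1}\zeta(0)\in H^{-3}_{(0)}$, whence $\zeta\in C^0(I,H^{2m-1}_{(0)})$. Induction on $m$ concludes. $\square$

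### 4.2 Proof of Proposition 5

*First step: Reduction to a finite sine sum with nonzero derivative at $x=1$.* Choose $\Lambda>1$ with $\xi_0(1/\Lambda)\ne0$. At $x=1$, the sum in (8) equals

$$\sum_{j\ge0}(2j+1)e^{i\omega j(j+1)}\tilde\xi_0\big((2j+1)/\Lambda\big).$$

This is a nonzero trigonometric polynomial in $\omega$. So an arbitrarily short compression achieves $\partial_x\xi(1)\ne0$.

Now hold the wall at rest for a time $T$ so short that this property persists. By Proposition 7 there is a finite-dimensional space $E$ of finite sine sums such that $(\ell,e)\mapsto\xi(T)+e$ is a submersion into $H^3_{(0)}$ at $(0,0)$. This map takes some arbitrarily small $(\ell,e)$ to a finite sine sum. For that $\ell$, the state $\xi(T)$ is itself a finite sine sum, and $\partial_x\xi(T,1)\ne0$.

*Second step: A move of maximal rank.* Start from this configuration and fix $\varepsilon>0$. Hold the wall at rest on a short interval $I$. By Proposition 7, the corresponding annihilator is a finite-dimensional space $Z_0\subset H^3_{(0)}\times\mathbb R$ of pairs $(\zeta(0),c)$.

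Consider all moves of size less than $\varepsilon$ that begin with this one. For each of them, the range of $d\Theta(0)$ contains the range for $I$, transported by (4). It is therefore closed, and its annihilator is the subspace $Z\subset Z_0$ on which (6) holds throughout the move.

Call such a move *minimal* if $\dim Z$ is as small as possible. Prolongation can only decrease $Z$. Hence every sufficiently short prolongation of a minimal move is minimal and has the same $Z$. Fix a minimal move and an element of $Z$, with associated solution $\zeta$.

*Third step: $\mathrm{Re}(\xi\bar\zeta)\equiv0$ at the end of every minimal move with this $Z$.* Let $\xi_0,\zeta_0$ be the values at the end of such a move, and put $m=\mathrm{Re}(\xi_0\bar\zeta_0)$. Prolong the move by the compression of Lemma 4, with any $\Lambda>1$ and $\omega$ large.

By (6), $\dot\sigma+2u\sigma$ is $C^1$, and during the compression its derivative is bounded independently of $\omega$. Since

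$$\frac{d}{dt}(L^2\sigma)=L^2(\dot\sigma+2u\sigma),$$

the quantity $L^2\sigma$ changes by $O(1/\omega)$. So the final value of $\sigma$ tends to $\int_0^1(\Lambda y)^2m(y)\,dy$.

On the other hand, (7) and the Riemann–Lebesgue lemma show that it tends to $\int_0^1\mathrm{dist}(\Lambda y,2\mathbb Z)^2m(y)\,dy$. For $s\ge0$,

$$\mathrm{dist}(s,2\mathbb Z)^2=s^2-4\sum_{j\ge1,\ j\text{ odd}}(s-j)_+.$$

Thus $H(a)=\int_0^1(y-a)_+m(y)\,dy$ satisfies

$$H(a)+H(3a)+H(5a)+\dots=0,\qquad 0<a<1.$$

As $H=0$ on $[1,\infty)$, induction gives $H=0$ on $[3^{-k},\infty)$ for every $k$. Hence $m=H''=0$.

*Fourth step: Conclusion.* The third step also applies at the end of the compression. By (7), for each $x$,

$$\sum_{j,k}e^{i\omega(j-k)(x+j+k)}B(y_j,y_k)\longrightarrow0\quad\text{as }\omega\to\infty,$$

where

$$B(y,y')=\tilde\xi_0(y)\overline{\tilde\zeta_0(y')}+\tilde\zeta_0(y)\overline{\tilde\xi_0(y')}.$$

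For irrational $x$, the frequencies with $j\ne k$ are nonzero and distinct. Averaging in $\omega$ gives $B(y_j,y_k)=0$ for $j\ne k$. Letting $\Lambda\to\infty$, we get $B\equiv0$ by continuity.

Choose $y'$ with $\xi_0(y')\ne0$. Then $B(\cdot,y')=0$ shows that $\zeta_0=\alpha\xi_0$ for some $\alpha\in\mathbb C$, and $\alpha$ is imaginary because $m=0$. So $\zeta=\alpha\xi$ at all times. Then $\sigma=\rho=0$, and (6) gives $c=0$.

The closed range of $d\Theta(0)$ is therefore the whole tangent space of $\mathcal S\times\mathbb R$. $\square$

## 5 Reaching compactly supported states

Let $\gamma(s)=s^{-1}e^{-1/(2s)}$, so that $\int_0^s\gamma^2=e^{-1/s}$. A function $g\in C_c^\infty(0,L)$ is a *bump* if:

- the set $\{g\ne0\}$ is an interval $(a,b)$;
- $g=c_-\gamma(z-a)$ just to the right of $a$, and $g=c_+\gamma(b-z)$ just to the left of $b$, for some constants $c_\pm\in\mathbb C\setminus\{0\}$.

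Bumps are dense in $H^3_0(0,L)$. Indeed, let $f\in C_c^\infty(a,b)$ with $[a,b]\subset(0,L)$, and let $g$ be a bump that is positive exactly on $(a,b)$. Then $f+\alpha g$ is a bump for every nonzero $\alpha\in\mathbb C$ outside the null set $(-f/g)((a,b))$.

**Proposition 8.** *For every configuration and every $\varepsilon>0$ there are a length $L$ and an open set $\mathcal O\subset\mathcal S$ such that:*

- *every $(L,\xi)$ with $\xi\in\mathcal O$ is reached from that configuration by a move of size less than $\varepsilon$;*
- *the physical wave function of one of these configurations is a bump.*

**Proof of Proposition 8:** Proposition 5 gives a nonempty open set with the first property. Fast compressions carry it locally to other such sets. By the density of bumps, it suffices to obtain a set containing a state with $\partial_x\xi(0)=\partial_x\xi(1)=0$.

We use twice the following consequence of Brouwer's theorem: a continuous map from a closed ball centered at $0$ in $\mathbb C^2$ has a zero if it is uniformly close enough to a linear isomorphism.

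*First step: A state vanishing at $2/5$ and $4/5$.* Choose a finite sine sum $\xi_0\in\mathcal O$, and an integer $n$ larger than its degree. Take $\Lambda=5n$ and $\omega\in2\pi(1+5\mathbb N)$.

For $x\in\{2/5,4/5\}$, the sum in (7) runs over $5n$ consecutive integers $j$, and $e^{i\omega j(x+j)}=e^{2\pi ijx}$. Applied to the mode $e^{i\pi ky}$ on $[-1,1]$, it is a geometric sum independent of $\omega$. At $x=2/5$ it is nonzero exactly when $k\equiv-2n$ modulo $5n$. At $x=4/5$ it is nonzero exactly when $k\equiv n$ modulo $5n$.

So for the data

$$\xi_0+\alpha_1\sin(2n\pi x)+\alpha_2\sin(n\pi x),$$

the leading terms at the two points are $(c_1\alpha_1,c_2\alpha_2)$, with $c_1c_2\ne0$. For $\alpha$ in a small ball, these data lie in $\mathcal O$ after normalization, which only multiplies the leading terms by a factor close to 1. For large $\omega$, Brouwer's theorem gives a final state vanishing at both points.

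*Second step: Conclusion.* Rename this state $\xi_0$, and the new open set $\mathcal O$. Take $\Lambda=5/2$ and $\omega\in2\pi\mathbb N$. For data $f$, formula (8) reads

$$\omega^{-1}\big(\partial_x\xi(T,1),\,\partial_x\xi(T,0)\big)=i\Lambda^{-1/2}\big(f(2/5),\,2f(4/5)\big)+o(1).$$

Let $f$ be the normalization of $\xi_0+\alpha_1\chi_1+\alpha_2\chi_2$, where $\chi_1,\chi_2$ are cut-off functions with disjoint supports, equal to 1 at $2/5$ and $4/5$ respectively. For large $\omega$, Brouwer's theorem gives a small $\alpha$ for which both derivatives vanish. $\square$

## 6 Approximate controllability by reflections

**Proposition 9.** *Let $g_0\in C_c^\infty(0,L_0)$ and $g_1\in C_c^\infty(0,L_1)$ be bumps with the same $L^2$-norm. There is a sequence of moves from length $L_0$ to length $L_1$, starting at $\Phi=g_0$, whose sizes tend to zero and whose final wave functions tend to $g_1$ in $H^3(0,L_1)$.*

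We work with (1) and put $\tau=hs$ with $h$ small:

$$ih\partial_s\Phi+h^2\partial_z^2\Phi=h^2F(|\Phi|^2)\Phi. \tag{9}$$

The associated phases solve the eikonal equation $\partial_sS+(\partial_zS)^2=0$, and rays have velocity $2\partial_zS$.

### 6.1 Three reflections

Let $0<a<b<L_0$. Let $P$ be smooth and positive near $[a,b]$, with $P'<0$ and

$$2bP(a)<a^2,\qquad(2b-a)P(a)<2bP(b). \tag{10}$$

We construct a wall motion that takes a particle at rest at $y\in[a,b]$ and leaves it at rest at $P(y)$. Put

$$D=y+P(y),\qquad s_1=\tfrac12\int_y^bD,\qquad s_2=s_1+\tfrac14yD,\qquad s_3=s_1+\tfrac14D^2.$$

These three times decrease with $y$, since

$$s_1'=-D/2,\qquad s_2'=(yP'-P)/4,\qquad s_3'=DP'/2.$$

Moreover

$$4\big(s_2(b)-s_1(a)\big)=a^2+bP(b)-2\int_a^bP,$$

$$4\big(s_3(b)-s_2(a)\big)=2bP(b)+P(b)^2-aP(a)-2\int_a^bP.$$

Both are positive by (10). So all the times $s_1$ precede all the times $s_2$, which precede all the times $s_3$.

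The ray labelled $y$ is $z=y$ for $s\le s_1(y)$, and $z=P(y)$ for $s\ge s_3(y)$. In between it is $z=|Y|$, where

$$Y=y-D\theta,\qquad\theta=4(s-s_1)/D^2\in[0,1].$$

It meets the fixed wall at time $s_2(y)$. At fixed $s$,

$$\partial_yY=-(1-\theta)+\theta P'<0. \tag{11}$$

Thus $\theta$ is a smooth function of $(s,Y)$, and differentiation gives

$$\partial_Y\theta=-2/D,\qquad\partial_s\theta=-4/D^2.$$

The successive phases along the rays are

$$0,\qquad\theta(s,z),\qquad\theta(s,-z),\qquad1.$$

They solve the eikonal equation, and consecutive ones agree at the reflection points. Their momenta $\partial_zS$ are $0$, $-2/D$, $2/D$ and $0$.

Prescribe the wall $z=X(s)$ on two arcs by

$$X(s_1(y))=y,\qquad X(s_3(y))=P(y),\qquad y\in[a,b].$$

Its velocities there are $-2/D$ and $2/D$, so the reflections are transversal. By (11) and the ordering of the times, at each point of these arcs all the other rays lie strictly to the left of the wall.

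We may therefore extend $X$ to a smooth positive function that lies strictly to the right of all rays at all other times. We take it equal to $L_0$ near the initial time, and equal to any chosen constant larger than $P(a)$ near the final time.

### 6.2 Proof of Proposition 9

Define an increasing map $R$ from $\operatorname{supp}g_0$ onto $\operatorname{supp}g_1$ by

$$\int_0^{R(y)}|g_1|^2=\int_0^y|g_0|^2.$$

Near the left end points $a_0,a_1$ of the supports, this reads $(R-a_1)^{-1}=(y-a_0)^{-1}+\text{const}$. A similar formula holds at the right end points. So $R$ extends to a smooth diffeomorphism from a slightly larger interval $[a,b]\subset(0,L_0)$ into $(0,L_1)$. The arguments of $g_0$ and $g_1$ are constant near the end points. Hence

$$g_1(R(y))\sqrt{R'(y)}=e^{i\varphi(y)}g_0(y) \tag{12}$$

for some real $\varphi\in C_c^\infty(a,b)$.

Put $P_1(y)=\delta(K-y)$ on $R([a,b])$, and $P_0=P_1\circ R$ on $[a,b]$. Taking $K$ large and then $\delta$ small, both satisfy (10) on their respective intervals.

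Perform the motion of Section 6.1 for $P_0$. Follow it by the time reversal of the motion for $P_1$, which ends at length $L_1$. In this second half, the phases are obtained from those for $P_1$ by $S(s,z)\mapsto2-S(\text{const}-s,z)$.

The ray from $y$ ends at rest at $R(y)$. The time interval splits into six slabs with the following properties.

- **(a)** In each slab every ray is reflected exactly once, transversally, and all on the same wall. At the ends of the slab the rays are away from both walls.
- **(b)** The incoming rays fill a tube without crossing, and so do the outgoing rays. These tubes carry smooth phases $S^-$ and $S^+$, equal at the reflection points. Where the tubes meet, $\partial_zS^+\ne\partial_zS^-$.
- **(c)** Each outgoing phase is the next incoming phase. The first phase is $0$ and the last is $2$. By (11), $|\partial_yz|$ is continuous along each ray.

In the next statement, $s_1$ and $D$ are those associated with $P_0$.

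**Lemma 10.** *Let $X_1$ be real, smooth, and supported in $(s_1(b),s_1(a))$. Let $L=X+hX_1$, with $h^{-1}\in2\pi\mathbb N$. For small $h$, the solution of (9) with data $g_0$ exists during the whole motion. As $h\to0$, its final value tends in $H^3$ to the function $g$ supported in $\operatorname{supp}g_1$ such that*

$$g(R(y))\sqrt{R'(y)}=e^{2iX_1(s_1(y))/D(y)}g_0(y).$$

The proof is in Appendix B. Choose $X_1(s_1(y))=D(y)\varphi(y)/2$. By (12), $g=g_1$. These moves have size $O(h)$, which proves Proposition 9. $\square$

## 7 Proof of the main result

*First step: Any two configurations $\mathbf a,\mathbf b$ are joined by moves of arbitrarily small size.* Apply Proposition 8 to $\mathbf a$. We reach a configuration whose wave function is a bump $g_0$.

Apply it also to the complex conjugate of $\mathbf b$, and reverse time. This gives an open set of states, at some length $L_1$, each of which can be steered exactly to $\mathbf b$ by a short move. One of them has a bump $g_1$ as its wave function. By Proposition 9, a short move from $g_0$ enters this open set. Concatenating the three moves proves the claim.

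*Second step: Prescribed durations.* Let $\mathcal D(\mathbf a,\mathbf b)$ be the set of pairs $(T,\tau^*)$ realized by regular moves from $\mathbf a$ to $\mathbf b$. By Proposition 5 and the first step, it contains points arbitrarily close to $(0,0)$.

It also has interior points arbitrarily close to $(0,0)$. Take a short regular move from $\mathbf a$ to some $(L',\xi')$, with durations $(T_1,\tau_1)$. For small $\vartheta\ge0$, let $\xi'_\vartheta$ be the state that evolves into $\xi'$ in time $\vartheta$ with the wall at rest at $L'$. By the submersion theorem, $(L',\xi'_\vartheta)$ is reached by a regular move of durations $(T_1,\tau)$, for every $\tau$ near $\tau_1$. So the pairs $(T_1+\vartheta,\ \tau+L'^2\vartheta)$ belong to $\mathcal D(\mathbf a,(L',\xi'))$, and they fill a set with nonempty interior. It remains to append a short move to $\mathbf b$.

Next, $\mathcal D(\mathbf b,\mathbf b)$ is stable under addition. For every $L>0$, its closure contains $(\vartheta,L^2\vartheta)$ for all small $\vartheta>0$. To see this, go quickly to a fixed configuration of length $L$, wait for the time $\vartheta$, and return quickly. Hence $\mathcal D(\mathbf b,\mathbf b)$ is dense in $(0,\infty)^2$.

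Since $\mathcal D(\mathbf a,\mathbf b)+\mathcal D(\mathbf b,\mathbf b)\subset\mathcal D(\mathbf a,\mathbf b)$, we conclude that $\mathcal D(\mathbf a,\mathbf b)=(0,\infty)^2$.

*Third step: Conclusion.* Take $\mathbf a=(1,\psi_0)$ and $\mathbf b=(1,\psi_f)$. At both ends of the move, $\psi=\xi$. The move is regular, so the implicit function theorem gives the $C^1$ dependence on $(\psi_0,\psi_f)$, with $T$ and $\tau^*$ fixed. This proves Theorem 1. $\square$

## 8 The ground state: absence of exceptional values

Let $F(r)=\mp r$ and $\phi=\phi_\mu$. This function is symmetric about $1/2$, and $\phi'>0$ on $[0,1/2)$.

We use the following facts from [6, Sections 5–8]. The nonzero eigenvalues of the linearized operator are imaginary and have no generalized eigenvectors. They are the numbers $i\beta$ and $-i\beta$ for which $\beta>0$ and the system

$$f''\pm(\phi^2-\mu)f=\beta g,\qquad g''\pm(3\phi^2-\mu)g=\beta f \tag{13}$$

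has a nonzero solution with $f=g=0$ at $0$ and $1$. The conclusion of Theorem 2 holds whenever these eigenvalues are simple and the coefficients $\Gamma=\phi'(1)g'(1)/\beta$ are all nonzero. Theorem 2 thus follows from the next statement.

**Proposition 11.** *For every $\mu>\mp\pi^2$ and $\beta>0$, the Dirichlet solutions of (13) form a space of dimension at most one. Every nonzero such solution has $g'(1)\neq0$.*

**Proof of Proposition 11:** It suffices to consider real solutions. The space of Dirichlet solutions is the sum of its even and odd parts with respect to $1/2$. Put

$$W=\phi f'-\phi'f,\qquad\widehat W=\phi'g'-\phi''g.$$

Then $W'=\beta\phi g$ and $\widehat W'=\beta\phi'f$.

*First step: A nonzero even or odd Dirichlet solution has $f'(0)g'(0)<0$.* Otherwise we may assume that $f'(0),g'(0)\ge0$, and they are not both zero. Then $f$ and $g$ are positive just to the right of $0$. Indeed, if one first derivative vanishes, (13) makes the corresponding third derivative positive.

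As long as $f,g>0$ in $(0,1/2)$, both $W$ and $\widehat W$ are positive, so $f/\phi$ and $g/\phi'$ increase. Hence $f$ and $g$ remain positive on $(0,1/2)$. It follows that $f(1/2)>0$ and $\phi(1/2)f'(1/2)=W(1/2)>0$. This excludes both parities.

In particular, the even and odd parts each have dimension at most one.

*Second step: A symmetry.* Define

$$\mathcal Q(f,g)=\big(g'\pm2\beta^{-1}\phi W,\ f'\big).$$

With $B_1=\partial_x^2\pm(\phi^2-\mu)$ and $B_3=\partial_x^2\pm(3\phi^2-\mu)$, differentiating (13) gives

$$B_3f'=\beta g'\pm2\phi W,$$

$$B_1g'=\beta f'\mp2(3\phi\phi'g+\phi^2g'),\qquad B_1(\phi W)=\beta(3\phi\phi'g+\phi^2g').$$

So $\mathcal Q$ maps solutions of (13) to solutions. It reverses parity, and it exchanges Dirichlet and Neumann conditions at $0$ and $1$. Thus $\mathcal Q^2$ preserves the even and the odd Dirichlet solutions. By (13), it acts on the vector $(f'(0),g'(0))$ through the matrix

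$$\begin{pmatrix}\pm\mu&\beta\mp2\phi'(0)^2/\beta\\ \beta&\pm\mu\end{pmatrix}.$$

*Third step: Conclusion.* For a nonzero solution of either parity, this vector is an eigenvector of the matrix, by the first step. Together with the sign found there, this gives

$$f'(0)/g'(0)=-\sqrt{1\mp2\phi'(0)^2/\beta^2}.$$

An even and an odd solution would therefore have proportional Cauchy data, which is impossible. So the space has dimension at most one, and a nonzero element has a definite parity. Hence $|g'(1)|=|g'(0)|\ne0$. $\square$

## 9 Conclusion and perspectives

One movable wall controls the condensate exactly on the whole sphere $\mathcal S$, in any time and for any smooth $F$. This includes transitions between ground and excited states, and focusing nonlinearities for which uncontrolled solutions may blow up.

Large displacements of the wall cannot be avoided in short time. For $F=0$, if $L\ge r$ throughout the motion and $\chi\in C_c^\infty(0,r)$, then

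$$\Big|\int(\Phi(\tau^*)-\Phi(0))\bar\chi\Big|\le\tau^*\|\Phi(0)\|_{L^2}\|\chi''\|_{L^2}.$$

Two questions are left open. The proof gives no bound on the cost of control as $T\to0$. Nor does it decide whether an excited state is locally controllable with small controls, as in Theorem 2.

## A Fast compression: proof

We prove Lemma 4. The argument uses only that the nonlinearity is smooth and odd. It therefore applies also to the system (3)–(4) for the pair $(\xi,\zeta)$.

*First step: The control.* Put $M=\omega\Lambda/4$, $t_M=(\Lambda-1)/(4M)$ and $\kappa=L_0/L$. Then $v=-\ddot\kappa/(4\kappa)$. For $0<\delta<t_M$, choose

$$\kappa(0)=1,\qquad\dot\kappa=4M\,\mathbf 1_{[0,t_M]}*\delta^{-1}\mathbf 1_{[0,\delta]},\qquad T=t_M+\delta.$$

Then $v$ vanishes except on the first and last intervals of length $\delta$. On these intervals, $\delta v$ tends to $-M$ and to $M/\Lambda$ respectively as $\delta\to0$.

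Multiplication by $x^2$ is bounded on $H^2_{(0)}$, and $e^{-itA}$ is strongly continuous there. By Duhamel's formula and Gronwall's lemma, the evolutions over these two intervals tend to the multiplications by $e^{iMx^2}$ and $e^{-iMx^2/\Lambda}$. The convergence is uniform on compact subsets of $H^2_{(0)}$, and $|\xi|$ changes by $o(1)$ in $L^\infty$ on each interval.

It therefore suffices to study (3) in $H^2_{(0)}$ on $[0,t_M]$, with $v=0$, $\kappa=1+4Mt$ and data $e^{iMx^2}\xi_0$. Afterwards $\delta$ is chosen small in terms of $\omega$ and $K$. Existence in $H^3_{(0)}$ then follows from the $L^\infty$ bound and Proposition 3.

*Second step: An approximate solution.* The norm $|f|_M=\|f\|_{L^2}+M^{-2}\|f''\|_{L^2}$ on $H^2_{(0)}$ is preserved by $e^{-itA}$. It satisfies

$$\|f\|_{L^\infty}+M^{-1}\|f'\|_{L^\infty}\le CM^{1/2}|f|_M,\qquad|N(L,f)|_M\le C(\|f\|_{L^\infty})|f|_M. \tag{14}$$

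Let $G$ be the convolution of $\tilde\xi_0$ with an even, compactly supported mollifier of width $M^{-1/2}$. The function $\tilde\xi_0$ is Lipschitz, and its second derivative is an $L^2$ function plus Dirac masses at $\pm1$. Hence, uniformly on $K$, the derivative $G'$ is bounded, $G\to\tilde\xi_0$ uniformly, and

$$\|G-\tilde\xi_0\|_{L^2}\le CM^{-3/4},\qquad\|G^{(k)}\|_{L^2}\le CM^{k/2-3/4}\quad(k=2,3,4).$$

The function

$$\Xi=\kappa^{-1/2}\sum_je^{iM(x+2j)^2/\kappa}\,G\Big(\frac{x+2j}{\kappa}\Big)$$

is smooth, odd and 2-periodic. It is bounded in $L^\infty$ and in $|\cdot|_M$. A direct computation gives

$$(i\partial_t-A)\Xi=\kappa^{-5/2}\sum_je^{iM(x+2j)^2/\kappa}\,G''\Big(\frac{x+2j}{\kappa}\Big).$$

The bounds on $G$ yield

$$|(i\partial_t-A)\Xi|_M\le CM^{1/4},\qquad|\Xi(0)-e^{iMx^2}\xi_0|_M\le CM^{-3/4}.$$

*Third step: Conclusion.* Since $t_M=O(1/M)$, Duhamel's formula and (14) give $|\xi-\Xi|_M\le CM^{-3/4}$ as long as $\|\xi-\Xi\|_{L^\infty}\le1$. By (14) again,

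$$\|\xi-\Xi\|_{L^\infty}+M^{-1}\|\partial_x(\xi-\Xi)\|_{L^\infty}\le CM^{-1/4}.$$

So this estimate holds on all of $[0,t_M]$ for large $M$. Multiplying by $e^{-iMx^2/\Lambda}$ at time $t_M$ gives (7) and (8). $\square$

## B Geometric optics: proof

We prove Lemma 10.

*First step: Formal solution in one slab.* Extend the phases $S^\pm$ smoothly to the plane, and put $p^\pm=\partial_zS^\pm$. Let $\mathcal T^\pm$ be the incoming and outgoing tubes formed by the rays issued from $\operatorname{supp}g_0$. We look for

$$e^{iS^-/h}\sum_{n=0}^{13}h^nU_n\Big(s,z,\frac{S^+-S^-}{h}\Big),\qquad U_n(s,z,\vartheta)=\sum_{j\in\mathbb Z}U_{j,n}(s,z)e^{ij\vartheta}. \tag{15}$$

The $U_n$ are to be smooth for $0\le z\le X(s)$. We require $U_{0,n}$ to be supported in $\mathcal T^-$, $U_{1,n}$ in $\mathcal T^+$, and the other coefficients in $\mathcal T^-\cap\mathcal T^+$.

Let $N_{j,n}$ be the coefficient of $h^ne^{ij\vartheta}$ in the Taylor expansion of $F(|U|^2)U$, where $U=\sum h^nU_n$. It depends only on $U_0,\dots,U_n$. It has the same support properties, because a single harmonic produces no other.

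Put $S_j=S^-+j(S^+-S^-)$ and

$$T_j=\partial_s+2(\partial_zS_j)\partial_z+\partial_z^2S_j.$$

On the support of the $j$-th coefficient, the eikonal equations give

$$\partial_sS_j+(\partial_zS_j)^2=j(j-1)(p^+-p^-)^2.$$

So the terms of order $h^n$ in (9) cancel if

$$-j(j-1)(p^+-p^-)^2U_{j,n}+iT_jU_{j,n-1}+\partial_z^2U_{j,n-2}=N_{j,n-2}, \tag{16}$$

where terms with a negative second index are zero.

Suppose $U_0,\dots,U_{n-1}$ are known. We determine $U_n$ as follows.

1. For $j\ne0,1$, equation (16) determines $U_{j,n}$, by property (b). These coefficients decrease rapidly in $j$, and they vanish for $n=0$.
2. For $j=0$, equation (16) at order $n+1$ is a linear transport equation for $U_{0,n}$ along the incoming rays. Its initial value is the outgoing amplitude of the preceding slab. In the first slab it is $g_0$ for $n=0$, and zero for $n\ge1$.
3. For $j=1$, equation (16) at order $n+1$ is a transport equation for $U_{1,n}$ along the outgoing rays. Its initial value comes from the Dirichlet condition, as we now explain.

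Along the reflection arc of the displaced wall, $(S^+-S^-)/h$ is smooth in $h$ and equals $X_1(p^+-p^-)+O(h)$. Here $X_1=0$ except at the first reflection. Expand the Dirichlet condition in powers of $h$. At order $n$, it expresses $U_{1,n}e^{iX_1(p^+-p^-)}$ on the reflection arc in terms of quantities already known. By transversality, this determines a smooth $U_{1,n}$ supported in $\mathcal T^+$.

At order zero the condition is

$$U_{1,0}=-e^{-iX_1(p^+-p^-)}U_{0,0}. \tag{17}$$

*Second step: The approximate solution.* Extend the profiles smoothly across $z=X(s)$. Equations (16) hold to infinite order on that curve. So the errors they produce in the strip of width $O(h)$ beyond it are $O(h^\infty)$.

The function (15) thus satisfies (9) up to $O(h^{14})$. Its value $\beta(s)$ at $z=L$ satisfies $|\beta|+h|\beta'|=O(h^{14})$. We subtract $z\beta/L$.

At the ends of each slab only one harmonic is present, so the six pieces join continuously. We obtain a function $\Phi^{\rm app}$ with the following properties:

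- it equals $g_0$ initially and vanishes at both walls;
- it is $O(1)$ in $L^\infty$ and $O(h^{-4})$ in $H^4$;
- it solves (9) up to a uniform error $O(h^{14})$.

At leading order, the transport equations say that the amplitude times $|\partial_yz|^{1/2}$ is constant along the rays. By (17), the six reflections multiply this quantity by $(-1)^6e^{2iX_1(s_1(y))/D(y)}$. The final phase factor is $e^{2i/h}=1$. By property (c), the final value of $\Phi^{\rm app}$ is therefore $g+O(h)$ in $H^3$.

*Third step: A bound for the exact solution.* Work on an interval, starting at the initial time, on which $\|\Phi-\Phi^{\rm app}\|_{L^\infty}\le1$. In the variable $t$ this interval has length $O(h)$, and

$$\partial_t^kL=O(h^{-k}),\qquad\partial_t^kv=O(h^{-2-k}).$$

The control is smooth and constant near $t=0$, and $\xi(0)\in C_c^\infty(0,1)$. So $\dot\xi$ solves (4) with a source that is $C^1$ in time with values in $L^2$. Also $\mathcal V$ is $C^1$ in time as an operator on $L^2$, and $\dot\xi(0)\in H^2_{(0)}$. Thus $\dot\xi\in C^0H^2_{(0)}\cap C^1L^2$, and (3) may be differentiated twice.

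The source for $\dot\xi$ is $O(h^{-3})$ in $L^2$, and $\mathcal V$ is bounded on $L^2$ uniformly in $h$. The $L^2$ estimate and the equations give

$$\|\dot\xi\|_{L^2}+\|\xi\|_{H^2}\le Ch^{-2},\qquad\|\dot\xi\|_{H^2}\le C(\|\ddot\xi\|_{L^2}+h^{-4}).$$

The function $\ddot\xi$ solves (4) with a source whose $L^2$-norm is at most $C(h^{-5}+\|\dot\xi\|_{L^4}^2)$. By the Gagliardo–Nirenberg and Young inequalities,

$$\|\dot\xi\|_{L^4}^2\le C\|\dot\xi\|_{L^2}^{7/4}\|\dot\xi\|_{H^2}^{1/4}\le C(h^{-5}+\|\ddot\xi\|_{L^2}).$$

Gronwall's lemma gives $\|\ddot\xi\|_{L^2}\le Ch^{-4}$. By (3), $\|\xi\|_{H^4}\le Ch^{-4}$. Since $u=O(1/h)$, interpolation gives $\|\Phi\|_{H^4}\le Ch^{-4}$ as well.

*Fourth step: Conclusion.* The difference $e=\Phi-\Phi^{\rm app}$ vanishes initially and at both walls. On the same interval, (9) gives

$$\frac{d}{ds}\|e\|_{L^2}\le Ch\|e\|_{L^2}+Ch^{13}.$$

So $\|e\|_{L^2}\le Ch^{13}$, and

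$$\|e\|_{H^3}\le C\|e\|_{L^2}^{1/4}\|e\|_{H^4}^{3/4}\le Ch^{1/4}.$$

For small $h$ this improves the assumed bound $\|e\|_{L^\infty}\le1$. By Proposition 3, the solution exists and satisfies this estimate during the whole motion. $\square$

## References

[1] M. Ablowitz, D. Kaup, A. Newell, H. Segur, The inverse scattering transform – Fourier analysis for nonlinear problems, *Stud. Appl. Math.* 53 (1974).

[2] A. Balmaseda, D. Lonigro, J. M. Pérez-Pardo, On global approximate controllability of a quantum particle in a box by moving walls, arXiv:2208.13475.

[3] Y. Band, B. Malomed, M. Trippenbach, Adiabaticity in nonlinear quantum dynamics: Bose–Einstein condensate in a time-varying box, *Phys. Rev. A* 65 (2002).

[4] C. Bardos, G. Lebeau, J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, *SIAM J. Control Optim.* 30 (1992).

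[5] K. Beauchard, Controllability of a quantum particle in a 1D variable domain, *ESAIM Control Optim. Calc. Var.* 14 (2008).

[6] K. Beauchard, H. Lange, H. Teismann, Local exact controllability of a 1D Bose–Einstein condensate in a time-varying box, arXiv:1303.2713. Published as: Local exact controllability of a one-dimensional nonlinear Schrödinger equation, *SIAM J. Control Optim.* 53 (2015). Section numbers refer to the arXiv version.

[7] K. Beauchard, C. Laurent, Local controllability of 1D linear and nonlinear Schrödinger equations with bilinear control, *J. Math. Pures Appl.* 94 (2010).

[8] K. Beauchard, E. Pozzoli, Small-time approximate controllability of bilinear Schrödinger equations and diffeomorphisms, arXiv:2410.02383.

[9] R. Buffe, A. Duca, T. Robert, Low-regularity evolution and control for the nonlinear Schrödinger equation with singular bilinear interactions, arXiv:2611.33122.

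[10] R. Carles, *Semi-classical Analysis for Nonlinear Schrödinger Equations*, World Scientific, 2008.

[11] R. Castelli, H. Teismann, Rigorous numerics for NLS: bound states, spectra, and controllability, arXiv:1310.6531.

[12] S. Doescher, M. Rice, Infinite square-well potential with a moving wall, *Amer. J. Phys.* 37 (1969).

[13] A. Duca, R. Joly, D. Turaev, Control of the Schrödinger equation by slow deformations of the domain, arXiv:2203.00486.

[14] A. Duca, V. Nersesyan, Local exact controllability of the 1D nonlinear Schrödinger equation in the case of Dirichlet boundary conditions, arXiv:2202.08723.

[15] B. R. Frieden, Lossless conversion of a plane laser wave to a plane wave of uniform irradiance, *Appl. Opt.* 4 (1965).

[16] A. Krener, A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems, *SIAM J. Control* 12 (1974).

[17] V. Nersesyan, Global approximate controllability for Schrödinger equation in higher Sobolev norms and applications, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 27 (2010).

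[18] V. Nersesyan, Approximate controllability in Sobolev spaces of periodic nonlinear Schrödinger equations with bilinear controls, arXiv:2611.29569.

[19] V. Nersesyan, Small-time global exact controllability of nonlinear Schrödinger equations on the circle with bilinear controls, arXiv:2611.29575.
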